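\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Reflection of holomorphic curves]
{Reflection and compactness for holomorphic curves of arbitrary
topology with totally real boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a pseudoholomorphic curve in the complement of a totally real submanifold extends across the submanifold, provided that the submanifold and the almost complex structure are real analytic. Nothing is assumed about area, genus, or boundary values. This answers a question of Ivashkovich and Sukhov. In the same setting we obtain a compactness theorem for bordered holomorphic curves that needs no bound on the topology.
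\end{abstract}

\maketitle

\section{Introduction}

Gromov's compactness theorem needs a bound on the area of the curves and a bound on their topology. For closed curves the second can be dropped if one is content with convergence of currents. The limit is again a holomorphic curve by the regularity theorems of Taubes \cite{Ta}, Rivi\`ere--Tian \cite{RT}, and De Lellis--Spadaro--Spolaor \cite{DSS}, see \cite{DW}. For simple closed curves the area even bounds the genus, as Zhang \cite{Zh} has recently shown.

For curves with boundary on a totally real submanifold $L$ the compactness theorems in \cite{FZ,IShe,Ye} assume bounded topology, and here the area does not control the topology. The Riemann sphere slit along $k$ real intervals is a simple curve in $(\C P^1,\R P^1)$ with $k$ boundary circles and with area independent of $k$. A limit of curves of unbounded topology is, a priori, just a holomorphic curve in the complement of $L$. Handles, boundary circles, and singular points might accumulate at $L$.

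If the complex structure is integrable and $L$ is real analytic, this is ruled out by a theorem of Alexander \cite{Al}: a complex curve in the complement of $\R^n\subset\C^n$ and its conjugate fit together to form a complex curve. For non-integrable real analytic structures Ivashkovich and Sukhov \cite{ISu} proved a reflection principle for parametrised discs attached to $L$. At the end of their article they ask whether Alexander's theorem holds in that setting. The difficulty is that in general there is no antiholomorphic involution, so that a curve cannot be doubled. The continuation of a disc lives on a neighbourhood that depends on the disc, and it says nothing about points at which the topology accumulates. In this article we answer the question affirmatively in all dimensions.

\subsection{Formulation of the theorems}

Let $(M,J)$ be a real analytic almost complex manifold of dimension $2n$. Let $L$ be a real analytic totally real submanifold of dimension $n$ that is closed as a subset. A {\bf holomorphic curve} $X$ in an open set $U\subset M$ is a proper $J$-holomorphic map $f\co S\to U$ that is non-constant on each component. Here $S$ is any Riemann surface without boundary, possibly disconnected and of infinite genus. We write $X$ also for the image of $f$ and for the current $\int_X=\int_Sf^*$.

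Let $D_r\subset\C$ be the open disc of radius $r$, and put $D_r^*=D_r\setminus0$ and $D_r^{\pm}=D_r\cap\{\pm\im z>0\}$. A {\bf disc at} $o\in M$ is a non-constant $J$-holomorphic map $u\co D_r\to M$ with $u(0)=o$.

\begin{thm}\label{main}
Let $X$ be a holomorphic curve in $M\setminus L$.
\begin{itemize}
\item {\bf (Structure):} Near each $o\in L$ the set $X$ is a finite union of sets $u(D_r^*)$ with $u^{-1}(L)=\{0\}$ and of sets $u(D_r^+)$ with $u^{-1}(L)=(-r,r)$, where each $u$ is a disc at $o$.
\item {\bf (Reflection):} There are a neighbourhood $V$ of $L$ and a holomorphic curve $X^-$ in $V\setminus L$ such that the closure of $(X\cap V)\cup X^-$ in $V$ is a holomorphic curve in $V$.
\end{itemize}
\end{thm}

A locally rectifiable $2$-current with integer multiplicities is called {\bf holomorphic} if almost all of its tangent planes are positively oriented complex lines. A {\bf bordered curve} is a $J$-holomorphic map $(\Sigma,\partial\Sigma)\to(M,L)$ on a compact Riemann surface that is non-constant on each component. The boundary may be empty.

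\begin{thm}\label{currents}
Every compactly supported holomorphic current whose boundary is supported in $L$ is the current of a bordered curve.
\end{thm}

\begin{thm}\label{compact}
Consider a sequence of bordered curves of arbitrary topological types that stay in a compact set and have bounded area. Then a subsequence converges to a bordered curve, both in the sense of currents and in the Hausdorff distance of the images.
\end{thm}

Theorems \ref{main} and \ref{currents} are false for smooth $L$, see Section \ref{smooth}.

\subsection{Interior theory}\label{interior}

We use the following theorem. It is the regularity theorem for semicalibrated currents of \cite{DSS} applied to a Hermitian form, cf.\ \cite{DW}.

\begin{thm}\label{int}
A holomorphic current without boundary in a smooth almost complex manifold is the current of a holomorphic curve.
\end{thm}

We also use the standard local properties of discs, see \cite{MW} and \cite[Appendix E]{MS}. Near its centre a disc is a cyclic branched cover of an injective disc. Two discs at $o$ whose intersection points accumulate at $o$ have the same image near $o$. Consequently, a closed set that is locally a finite union of discs is the image of a holomorphic curve that is injective off a discrete set, its normalisation.

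\subsection{Method}

The basic tool is the idea of Frauenfelder and Zehmisch \cite{FZ} to Lagrangefy the boundary condition: near $L$ one measures energy by an auxiliary exact form whose primitive vanishes on $L$, so that Stokes's theorem produces no boundary terms. We observe that this requires no knowledge of the boundary of the curve, and that the primitive may have poles of high order. Such primitives will replace the missing involution.

In Section \ref{sec:prim} they give area bounds and a tangent line. In Section \ref{sec:discs} we approximate the curve by discs that meet $L$ along an arc, and we obtain a formal Puiseux series. In Section \ref{sec:conv} we show that the series converges. The point there is that the estimates lose only a power of the order of the pole, which a Newton iteration can absorb. Section \ref{sec:gen} contains generalizations and an example.

Several other ingredients have known models. The proof of finite area adapts arguments of Chirka \cite{Chi} and Sibony \cite{Sib}, with the plurisubharmonic function of Duval \cite{Du}. Symmetric functions of the sheets are classical in the integrable case \cite{Chi}. Approximation by a succession of branched surfaces goes back to Chang \cite{Cha}. Reflection for linear equations with analytic coefficients is due to Lewy \cite{Le}, and a reflected average of the sheets was used by De Lellis and Zhao \cite{DZ} for Dirichlet minimisers.

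\section{Primitives that vanish on the boundary}\label{sec:prim}

The results of this section also hold for smooth $J$ and $L$.

\subsection{Local coordinates}

Fix $o\in L$ and a chart in which $o=0$ and $L=\R^n$. The map $x+\rmi y\mapsto x+J(x)y$ defines real analytic coordinates $v=x+\rmi y\in\C^n$ in which $J=\rmi$ along $L=\R^n$. Near $0$ the Cauchy-Riemann equation, in a conformal coordinate $\zeta$ on $S$, reads
\begin{equation}\label{CR}
v_{\bar\zeta}=\cA(v)\,\overline{v_\zeta},
\end{equation}
where the complex matrix $\cA$ vanishes on $\R^n$. These properties survive real linear changes of coordinates. The standard form $\omega=\rmd(-y\cdot\rmd x)$ tames $J$ near $L$. It plays the role of the local symplectic form of \cite[Section 2.1]{FZ}.

The dot always denotes the complex bilinear product. Areas and norms on $S$ refer to the conformal metric $|v_\zeta|^2|\rmd\zeta|^2$, and we omit the area element from integrals. Balls $B_r$ are centred at $0$ unless stated otherwise. A $1$-form is {\bf admissible} if its pull-back to $\R^n$ vanishes.

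\subsection{Stokes's theorem}

\begin{lem}\label{stokes}
A holomorphic curve $X$ in $U\setminus\R^n$ has locally finite area in $U$, and
\begin{equation}\label{S}
\int_X\rmd\lambda=0
\end{equation}
for all admissible $\lambda$ with compact support in $U$.
\end{lem}

\begin{proof}
We work near $0$. On a unit vector $e$ the Levi form of a function $\varphi$ equals $\Hess\varphi(e,e)+\Hess\varphi(Je,Je)+O(|\rmd\varphi|)$. So it is bounded below for $|y|$, and it is at least $1$ for $|y|^2$ near $\R^n$. Choose a small $\rho$ and a smooth $\eta(x)\geq0$ with $\eta=0$ for $|x|\leq\rho$ and $\eta=1$ for $|x|\geq2\rho$. For large $K$ and small $h$ the Levi form of
\[
\varphi=|y|+K|y|^2-\eta(x)
\]
is at least $1$ on $\{|x|\leq3\rho,\,0<|y|\leq h\}$, and $h+Kh^2<1$.

Let $\chi(y)\geq0$ equal $1$ for $|y|\leq h/2$ and $0$ for $|y|\geq h$. Let $\vartheta$ be smooth and convex, with $\vartheta=0$ on $(-\infty,\varepsilon]$ and $\vartheta'=1$ on $[2\varepsilon,\infty)$. The supports of $\chi$ and $\vartheta(\varphi)$ meet in a compact set disjoint from $\R^n$. Hence
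\[
\int_X\chi\,\Delta\vartheta(\varphi)=\int_X\vartheta(\varphi)\,\Delta\chi .
\]
The right hand side is an integral over $\{|x|\leq2\rho,\,h/2\leq|y|\leq h\}$ and is bounded independently of $\varepsilon$. The left hand side controls the area of $X$ in $\{|x|\leq\rho,\,2\varepsilon\leq|y|\leq h/2\}$. This proves the first claim.

It follows that $\partial X$ is a locally flat chain supported in $\R^n$. By \cite[4.1.15]{Fe} it agrees with its push-forward under $v\mapsto x$. So it annihilates admissible forms.
\end{proof}

Formula \eqref{S} uses only the finiteness of the area. We say that $X$ is {\bf detached} if near $0$ its closure meets $\R^n$ at most in $0$. The boundary of $X$ is then a flat $1$-chain supported in a point, hence zero. By Theorem \ref{int} the structure statement of Theorem \ref{main} holds at $0$ for detached curves.

\subsection{Area ratios}

The next lemma does not require $\cA$ to vanish on $\R^n$.

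\begin{lem}\label{lower}
There is a constant $c>0$ with the following property. Let $|\cA|+s|\rmd\cA|\leq c$ on $B_s(v_0)$, and let $X$ be a holomorphic curve in $B_s(v_0)\setminus\R^n$ whose closure contains $v_0$. Then $X$ contains a point of $B_{s/2}(v_0)$ with $|y|\geq s/16$, and $\area(X)\geq cs^2$.
\end{lem}

\begin{proof}
Take $v_1\in X\cap B_{s/4}(v_0)$. For the first claim we may assume $|y_1|<s/16$. The function $|y|^2-|x-x_1|^2/4$ is plurisubharmonic, positive at $v_1$, and non-positive on $\R^n$. By the maximum principle it is at least $|y_1|^2$ at some $v\in X$ with $|v-v_1|=s/4$. There $|x-x_1|\leq2|y|$ and $|y-y_1|\leq2|y|$, so that $|y|\geq s/16$. The area bound follows from the interior monotonicity lemma \cite[Section 4.3]{Sik} in $B_{s/16}(v)$.
\end{proof}

Put $\lambda_0=\frac12\im(\bar v\cdot\rmd v)$ and $\omega_0=\rmd(\lambda_0/|v|^2)$. The form $\omega_0$ is invariant under dilations. It is non-negative on $\rmi$-complex lines, and at $v$ it vanishes only on the line $\C v$.

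\begin{lem}\label{upper}
For small $r$ we have $\area(X\cap B_r)\leq Cr^2$, and $\omega_0$ is integrable over $X\cap B_r$.
\end{lem}

\begin{proof}
Let $\Theta(r)=r^{-2}\int_{X\cap B_r}\omega$. Apply \eqref{S} to smoothings of $\big(\max(s,|v|)^{-2}-r^{-2}\big)_+\lambda_0$. For almost all $s<r$ this gives
\[
\Theta(r)-\Theta(s)=\int_{X\cap(B_r\setminus B_s)}\omega_0 .
\]
Since $\cA=O(|v|)$, we have $\omega_0\geq-C/|v|$ on $X$. Summation over dyadic annuli yields $\Theta(s)\leq\Theta(r)+Cr\sup_{[s,r]}\Theta$. Taking $Cr<1/2$ we see that $\Theta$ is bounded. Hence $1/|v|$ is integrable over $X$, and by the identity so is $\omega_0$.
\end{proof}

A {\bf piece} of $X$ is an open and closed subset of some $f^{-1}(B_r)$ whose image accumulates at $0$. The last two lemmas bound the number of disjoint pieces. Therefore, near $0$ the curve is a finite union of pieces that are {\bf indecomposable}, in the sense that they do not contain two disjoint pieces.

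\subsection{Convergence of currents}

\begin{lem}\label{conv}
Let $J^\nu\to J$ in $C^\infty_{\mathrm{loc}}(U)$, where $J=\rmi$ along $\R^n$. Let $X^\nu$ be $J^\nu$-holomorphic curves in $U\setminus\R^n$ with uniformly bounded area on compact subsets of $U$. Then a subsequence converges, as currents in $U$, to a holomorphic curve $Y$ in $U\setminus\R^n$. All limit points in $U$ of this subsequence lie in the closure of $Y$.
\end{lem}

\begin{proof}
A subsequence converges to a current $T$ of locally finite mass. It is non-negative on forms that are non-negative on complex lines. By the Federer--Fleming theorem \cite[4.2.17]{Fe} and Theorem \ref{int}, its restriction to $U\setminus\R^n$ is a holomorphic curve $Y$. Both $T$ and $Y$ satisfy \eqref{S}, hence so does the restriction $T-Y$ of $T$ to $\R^n$. Testing with $-\chi\,y\cdot\rmd x$ gives $(T-Y)(\chi\omega)=0$ for all cut-off functions $\chi$. As $\omega$ tames $J$ along $\R^n$, we get $T=Y$.

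Limit points off $\R^n$ belong to $Y$ by interior monotonicity. By Lemma \ref{lower} every limit point on $\R^n$ is approximated by such points.
\end{proof}

\subsection{The tangent line}

\begin{lem}\label{line}
If $X$ is indecomposable, there is a complex line $\ell$ with $\dist(v,\ell)=o(|v|)$ on $X$.
\end{lem}

\begin{proof}
Call a limit of $X/r^\nu$ with $r^\nu\to0$ a tangent cone. By Lemma \ref{upper} the form $\omega_0$ vanishes on it. So it is a finite sum of halves of conjugation invariant lines and of lines that meet $\R^n$ only in $0$.

Fix one tangent cone $Y=\lim X/r^\nu$. Choose real linear coordinates $v=(z,w)\in\C\times\C^{n-1}$ such that its lines lie in $W\cup0$, where $W=\{\max_j|w_j|<|z|\}$. Let $\chi$ increase from $0$ to $1$ inside $(1,2)$. For $k\geq0$ consider
\[
\mu_{jk}(r)=\im\int_X\rmd\chi(|v|/r)\wedge w_j^kz^{-k-1}\rmd z .
\]
For a tangent cone in $\overline W$ this integral is $\pi$ times the $k$-th power sum of the slopes $w_j/z$. Here a half contributes its real slope, and a full line contributes its slope and the conjugate slope. These power sums determine the set of slopes.

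The form $\im(w_j^kz^{-k-1}\rmd z)$ is admissible. Its differential is the imaginary part of a $(2,0)$-form, so it is $O(1/|v|)$ on $X\cap W$ by \eqref{CR}. If $X\cap\{s<|v|<2r\}\subset W$, then \eqref{S} gives
\begin{equation}\label{drift}
|\mu_{jk}(r)-\mu_{jk}(s)|\leq C_kr .
\end{equation}

Suppose that $X\setminus W$ accumulates at $0$. Let $s^\nu>0$ be the largest value of $|v|\leq r^\nu$ on $\overline X\setminus W$. Then $s^\nu/r^\nu\to0$. A tangent cone along $s^\nu$ lies in $\overline W$ and has a slope of modulus $1$, by Lemma \ref{conv}. By \eqref{drift} it has the same slopes as $Y$, which is a contradiction.

So $X\subset W$ near $0$. By \eqref{drift} all tangent cones now lie in one finite union of lines. The directions of $X$ approach this finite set, and by indecomposability they approach only one element.
\end{proof}

If $\ell\cap\R^n=0$, then $X$ is detached. Otherwise we choose real coordinates in which $\ell=\C\times0$.

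\section{Approximation by real discs}\label{sec:discs}

\subsection{Convention}

An {\bf arc} of multiplicity $m\geq1$ is a convergent power series $\gamma(t)=(t^m,g(t))$ with coefficients in $\R\times\R^{n-1}$ and $g=O(t^{m+1})$. For $R\in[1/2,1]$ the norm
\[
\Big\|\sum F_{ab}z^a\bar z^b\Big\|_R=\sum(1+a+b)^2|F_{ab}|R^{a+b}
\]
defines a Banach algebra of power series. We fix a small $\kappa>0$ that depends only on $n$ and $m$.

Dilate $t$ by a large factor and $\C^n$ by the $m$-th power of this factor. We then have $\|g\|_R\leq\kappa$. Moreover, the Taylor series of $\cA$ and $J-\rmi$ in $(v,\bar v)$ have majorants bounded by $\kappa$ on the polydisc of radius $10(1+m)^2$, and the area bound of Lemma \ref{upper} holds up to that radius. This normalisation is understood from now on. Constants $C$ may depend on $n$, $m$, and the area ratio in Lemma \ref{upper}, but not on $\gamma$, $R$, or $\kappa$. Constants in front of $\kappa$ depend only on $n$ and $m$. Asymptotic statements for $z\to0$ are not meant to be uniform.

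\subsection{The disc of an arc}

Define an operator $I$ on monomials by
\[
I(z^a\bar z^b)=\frac{z^a\bar z^{b+1}-z^{a+b+1}}{b+1}.
\]
Then $\db IF=F$, where $\db=\partial/\partial\bar z$, and $IF$ vanishes on the real axis. A power series $u$ solves \eqref{CR} and restricts to $\gamma$ on the real axis if and only if
\begin{equation}\label{fix}
u=\gamma(z)+I\big(\cA(u)\,\db\bar u\big).
\end{equation}
On monomials one checks that the bilinear map $(F,G)\mapsto I(F\,\db G)$ adds total degrees and has norm at most $2$. For $\|g\|_R<2\kappa$ the contraction principle therefore gives a solution $u=u_\gamma$. It depends analytically on $\gamma$, and
\[
\|u_\gamma-\gamma\|_R\leq C\kappa,\qquad
\|u_{\gamma'}-u_\gamma\|_R\leq2\|\gamma'-\gamma\|_R .
\]

Equation \eqref{fix} determines $u$ degree by degree. So $u_\gamma$ is unique, and the disc of $\gamma(\pm t^q)$ is $u_\gamma(\pm z^q)$. If $\gamma'-\gamma=O(t^N)$, the recursion shows that
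\begin{equation}\label{jets}
u_{\gamma'}-u_\gamma=(\gamma'-\gamma)(z)+O(|z|^{N+1}),\qquad
u_{\gamma'}-u_\gamma=\dot u+O(|z|^{2N}),
\end{equation}
where $\dot u$ is the derivative of $u_\gamma$ in the direction $\gamma'-\gamma$. It also shows that only monomials with $a,b\in\{0\}\cup[m,\infty)$ occur in $u$. Hence $u_z$ is divisible by $z^{m-1}$, and $u_{\bar z}$ is divisible by $\bar z^{m-1}$.

\subsection{The chart of an arc}

For $z\in D_R$ and $w$ in the unit ball of $0\times\C^{n-1}$ put
\[
\Phi(z,w)=u(z)+\re w+J\big(u(z)\big)\im w,\qquad Z=z^m .
\]
For real $z$ we have $\Phi(z,w)=\gamma(z)+w$. By the divisibility just noted, the matrix of $\rmd\Phi$ with respect to $(\rmd Z,\rmd w)$ is a power series in $z,\bar z,w,\bar w$. Its difference from the identity has a majorant bounded by $C\kappa$, and so have its first derivatives. In particular, $\Phi$ is a local diffeomorphism on $\{z\neq0\}$.

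Along $w=0$ the differential $\rmd\Phi$ is complex linear. In the local coordinates $(Z,w)$ the structure $\Phi^*J$ is therefore described, as in \eqref{CR}, by a matrix $\cB(z,w)$ with $\cB(z,0)=0$. It is a power series, and we have
\[
|\cB|+|Z||\rmd_Z\cB|\leq C\kappa|w|,\qquad|\rmd_w\cB|+|\rmd_w^2\cB|\leq C\kappa .
\]
On a $\Phi^*J$-holomorphic curve this gives
\begin{equation}\label{dbar}
|\db Z|+|\db w|\leq C\kappa|w| .
\end{equation}

Let $A_0(z)w$ be the part of the $(w,Z)$-block of $\cB$ that is real linear in $w$, and put $A=m\bar z^{m-1}A_0$. Expanding $\rmd w\wedge\rmd Z=\db w\wedge\partial Z+\partial w\wedge\db Z$ on the curve we get
\begin{equation}\label{lin}
\begin{gathered}
|\rmd w\wedge\rmd z|\leq C|z|^{1-m}|w|,\\
\big|\rmd w\wedge\rmd z-A(z)w\,\rmd\bar z\wedge\rmd z\big|
\leq C|z|^{1-m}|w|\big(|\rmd w|+|w|\big).
\end{gathered}
\end{equation}
So the linearised equation for graphs over $w=0$ is $\db W=AW$. Write $A(z)w=\sum z^a\bar z^b(A_{ab}w+A'_{ab}\bar w)$ and $a_l=\sum_{a+b=l}(|A_{ab}|+|A'_{ab}|)$. Then
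\begin{equation}\label{major}
\sum a_lR^l\leq C\kappa .
\end{equation}

\subsection{Curves carried by an arc}\label{carried}

Let $X$ accumulate at $0$. We say that $X$ is {\bf carried} by $\gamma$ if, wherever $f$ is close to $0$, we have $f=\Phi(z,w)$ with continuous functions $z\neq0$ and $w$ such that
\begin{itemize}
\item $z\to0$ and $w=o(|z|^m)$ as $f\to0$, and
\item $\im z\to0$ whenever $f$ tends to a point of $\R^n\setminus0$.
\end{itemize}
In the second case $\im w\to0$ as well. So for small $r$ the lift $(z,w)$ is a $\Phi^*J$-holomorphic curve in the complement of $\R^n$ over $D_r^*$. It satisfies \eqref{S}, and its part over $D_r^*$ has area at most $Cr^{2m}$. The map $z$ is proper over $D_r^\pm$. We denote its degrees by $d^\pm$ and put $d=d^++d^-$.

Lifts are found as follows. Suppose that a continuous function $\tau\neq0$ satisfies $\tau\to0$ and $f-u(\tau)=o(|\tau|^m)$ as $f\to0$. Suppose also that $\im\tau\to0$ whenever $f$ tends to a point of $\R^n\setminus0$. In the coordinates $(Z,w)$ around $(\tau^m,0)$ the differential of $\Phi$ is close to the identity. Hence $f=\Phi(z,w)$ has a unique solution near $(\tau,0)$, and
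\begin{equation}\label{lift}
|z^m-\tau^m|+|w|\leq C|f-u(\tau)| .
\end{equation}
The solution depends continuously on $(\tau,f)$ and is real if $\tau$ and $f$ are real. So $X$ is carried by $\gamma$. For example, a curve tangent to $\C\times0$ is carried by $(t,0)$, with $\tau$ the first coordinate of $f$.

\begin{lem}\label{energy}
Let $\chi(z)$ be smooth with compact support in $D_r^*$. Let $b\geq0$ be an integer with $b|w|\leq|Z|$ on $X$. Put $F=w/z^b$ and let $\sigma\in\{2,40\}$. Then
\[
\int_X\chi^2|F|^{\sigma-2}|\rmd F|^2\leq
C\int_X\big(\kappa^2\chi^2+|\rmd\chi|^2\big)|F|^\sigma .
\]
\end{lem}

\begin{proof}
The form $\lambda=|F|^{\sigma-2}\im(\bar F\cdot\rmd F)$ is admissible, because $F$ is real on $\R^n$. In a conformal coordinate the density of $\rmd\lambda$ is at least
\[
|F|^{\sigma-2}\big(2|F_\zeta|^2-\sigma|F_{\bar\zeta}|^2\big).
\]
By \eqref{dbar} we have $|\db F|\leq C\kappa|F|$. Apply \eqref{S} to $\chi^2\lambda$ and use the Cauchy-Schwarz inequality.
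\end{proof}

\subsection{Rescaling}

\begin{lem}\label{rescale}
Let $X$ be carried by $\gamma$. Then $d^\pm\geq0$ and $d\geq1$. Let $r^\nu\to0$, and let $h^\nu>0$ satisfy $h^\nu=O\big((r^\nu)^m\big)$ and $|w|\leq h^\nu$ over $D^*_{r^\nu}$. Then a subsequence of $(z/r^\nu,w/h^\nu)$ converges over $D_1^*$, as in Lemma \ref{conv}, to an $\rmi$-holomorphic curve $Y$ with the following properties.
\begin{itemize}
\item The functions
\[
P_{jk}(z)=\sum_{(z,w)\in Y}w_j^k+\sum_{(\bar z,w)\in Y}\bar w_j^k,\qquad\im z\neq0,
\]
extend holomorphically to $D_1$. Points are counted with multiplicity.
\item At each point $(z,w)$ of the closure of $Y$ with $z\in D_1^*$, the number $w_j$ is a root of the monic polynomial of degree $d$ with power sums $P_{j1}(z),\dots,P_{jd}(z)$.
\end{itemize}
\end{lem}

\begin{proof}
We drop the index $\nu$. The matrix $\cB(rz,hw)$ is $O(h)$ in $C^\infty_{\mathrm{loc}}$, and rescaling multiplies its blocks by $1$, $r^m/h$, or $h/r^m$. So the rescaled structures tend to $\rmi$. The rescaled areas are locally bounded by Lemma \ref{energy} with $b=0$ and $\sigma=2$. Thus Lemma \ref{conv} applies.

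The function $z$ is non-constant on each component of $Y$. Otherwise the harmonic functions $\im w_j$ would tend to zero at infinity on that component, and $w$ would be constant too. Hence the points with $\im z\neq0$ are dense in $Y$, and $Y$ is a branched cover of $D_1^\pm$ with $d^\pm$ sheets. So $d^\pm\geq0$. If $r/2$ runs through values of $|z|$ on $X$ and $h=r^m$, the limit is non-empty. So $d\geq1$.

Let $\varphi$ be a test function on $D_1^*$ with $\varphi(\bar z)=\overline{\varphi(z)}$. The form $\im(\varphi w_j^k\rmd z)$ is admissible, so that
\begin{equation}\label{trace}
0=\im\int_Y\rmd\varphi\wedge w_j^k\rmd z=\int_{D_1}P_{jk}\,\db\varphi .
\end{equation}
Such $\varphi$ span all test functions over $\C$. Hence the bounded function $P_{jk}$ is holomorphic. The last claim is clear for $\im z\neq0$ and follows by density.
\end{proof}

\subsection{The leading term}

The {\bf order} of $X$ with respect to $\gamma$ is
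\[
\alpha=\sup\big\{a : w=O(|z|^a)\big\}\in[m,\infty].
\]

\begin{lem}\label{lead}
Let $X$ be indecomposable and carried by $\gamma$ with finite order $\alpha$. Then $\alpha$ is a rational number $p/q$, written in lowest terms. There are a non-zero $c\in\C^{n-1}$ and a continuous function $\tau$ such that
\[
z=\tau^q,\qquad w=c\,\tau^p+o(|\tau|^p).
\]
\end{lem}

\begin{proof}
Let $\Lambda$ be the set of fractions with denominator at most $d$, and let $\alpha'$ be its smallest element above $\alpha$. Choose $\beta<\alpha$ with $d(\alpha-\beta)<1$ and $[\beta,\alpha)\cap\Lambda=\emptyset$, and with $\beta>m$ if $\alpha>m$. Put
\[
h(r)=\sup_{|z|\leq r}|w|\,(r/|z|)^\beta .
\]
Then $0<h(r)=O(r^m)$.

Let $\chi$ increase from $0$ to $1$ inside $(1/4,1/2)$. For those $1\leq k\leq d$ for which $k\alpha$ is an integer put
\[
\mu_{jk}(r)=\im\int_X\rmd\chi(|z|/r)\wedge w_j^kz^{-k\alpha-1}\rmd z .
\]
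By \eqref{lin} the differential of $w_j^kz^{-k\alpha-1}\rmd z$ is $O(|w|^k|z|^{-k\alpha-m})$ on $X$. We apply \eqref{S} and sum over dyadic annuli. This shows that $\mu_{jk}(r)$ has a limit $\mu_{jk}$ as $r\to0$, with
\begin{equation}\label{mom}
|\mu_{jk}(r)-\mu_{jk}|=O\Big(r^m\big(h(r)/r^\alpha\big)^k\Big).
\end{equation}
Let $Y$ be a limit as in Lemma \ref{rescale}. By the second equality in \eqref{trace} and Cauchy's formula, the coefficient of $z^{k\alpha}$ in $P_{jk}$ is
\begin{equation}\label{coef}
\frac1\pi\lim\mu_{jk}(r^\nu)\big((r^\nu)^\alpha/h^\nu\big)^k .
\end{equation}
Put $\mu=\max|\mu_{jk}|^{1/k}$, with $\mu=0$ if there is no such $k$.

We claim that there are $\theta\in(0,1)$ and $K$ such that for all small $r$
\begin{equation}\label{claim}
\sup_{|z|=\theta r}|w|\leq\tfrac12\theta^\alpha h(r)+K\mu r^\alpha .
\end{equation}
Suppose that for a given $\theta$ this fails along $r^\nu\to0$ with $K=\nu$. Put $h^\nu=h(r^\nu)$. Then $\mu(r^\nu)^\alpha/h^\nu\to0$. The limit $Y$ satisfies $|w|\leq|z|^\beta$, and the coefficients \eqref{coef} vanish by \eqref{mom}. So $P_{jk}$ vanishes to order at least $k\alpha'$, and the Schwarz lemma gives $|P_{jk}|\leq d|z|^{k\alpha'}$. It follows that $|w|\leq C_0|z|^{\alpha'}$ on the closure of $Y$, where $C_0$ depends only on $n$ and $d$. But this closure contains a point with $|z|=\theta$ and $|w|\geq\theta^\alpha/2$. For small $\theta$ this is a contradiction.

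We apply \eqref{claim} at all radii $s\leq r$ and multiply by $(r/s)^\beta$. This yields
\[
h(\theta r)\leq\tfrac12\theta^\alpha h(r)+K\mu r^\alpha .
\]
Hence $h(r)=O(r^\alpha)$. If $\mu$ were zero, the order would exceed $\alpha$. So $\mu>0$. In particular, $\alpha\in\Lambda$, and $w$ is not $o(|z|^\alpha)$.

Now consider $(z/r,w/r^\alpha)$. By Lemma \ref{rescale}, applied on larger and larger discs, limits exist over all of $\C\setminus0$. Their functions $P_{jk}$ are entire and bounded by a multiple of $|z|^{k\alpha}$. Thus $P_{jk}=\mu_{jk}z^{k\alpha}/\pi$ if $k\alpha$ is an integer, and $P_{jk}=0$ otherwise. So all limits lie in one finite union of orbits of the action $(z,w)\mapsto(\tau^qz,\tau^pw)$ of $\C\setminus0$.

Therefore the points $(z/|z|,w/|z|^\alpha)$ approach a finite union of disjoint circles. By indecomposability they approach only one of them. It belongs to an orbit $\{(\tau^q,c\tau^p)\}$, and $c\neq0$ because $w$ is not $o(|z|^\alpha)$. The $q$ values of $c\tau^p$ over a given $z$ are distinct, and we define $\tau$ by the value closest to $w$.
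\end{proof}

\subsection{The formal series}

\begin{prop}\label{formal}
Let $X$ be indecomposable and not detached. In suitable real linear coordinates there are $m\geq1$ and a real formal power series $\hat g=O(t^{m+1})$ with the following property. For $N>m$, every arc $(t^m,g)$ with $g=\hat g+O(t^N)$ carries $X$ with $w=O(|z|^N)$. The functions $z$ belonging to any two such arcs have a ratio tending to $1$.
\end{prop}

\begin{proof}
By Lemma \ref{line} the curve is carried by $(t,0)$. Suppose that it is carried by an arc $\gamma$ with finite order $p/q$. Lemma \ref{lead} and $w=o(|z|^m)$ imply $p>mq$. The orbit found in that lemma meets $\R^n$, since otherwise $X$ would be detached. After rotating $\tau$ we may thus assume that $z=\pm\tau^q$ and that $c$ is real, with the sign $+$ if $q=1$.

If $f$ tends to a point of $\R^n\setminus0$ close to $0$, then $\tau^q$ becomes real and $(\tau/|\tau|)^p$ becomes almost real. As $p$ and $q$ are coprime, $\tau$ becomes real. Put
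\[
\gamma'(t)=\gamma(\pm t^q)+(0,c\,t^p).
\]
Up to the sign of the first coordinate this is an arc of multiplicity $mq$. By \eqref{jets} we have $f-u_{\gamma'}(\tau)=o(|\tau|^p)$. By \eqref{lift} the arc $\gamma'$ carries $X$ with $w'=o(|z'|^p)$. Lemma \ref{lead} shows that the new order exceeds $p$.

We repeat this step as long as the order is finite. The multiplicities stay bounded. Indeed, the integral of $\rmd\re Z\wedge\rmd\im Z$ over $X\cap\{|z|<r\}$ equals $md\pi r^{2m}/2$. Here $d\geq1$, and $\rmd\Phi$ tends to the identity at the origin, so Lemma \ref{upper} bounds $m$.

If the process stops, the last arc defines $\hat g$. Otherwise $q=1$ from some step on. The remaining steps add monomials of increasing degree, and these define $\hat g$. For a general $g$ the claim follows from \eqref{jets} and \eqref{lift}.
\end{proof}

\section{The series converges}\label{sec:conv}

Let $X$, $m$, and $\hat g$ be as in Proposition \ref{formal}. Throughout this section $N$ is large, and the constants do not depend on $N$. We say that $X$ is carried by $\gamma$ {\bf over} $D_R$ if $\|g\|_R\leq\kappa$ and the lift $(z,w)$ extends to an open subset of $S$ on which it is a proper map into $(D_R^*\times\C^{n-1})\setminus\R^n$.

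\subsection{Concentration inequality}

The first lemma turns an order of vanishing at $0$ into a decay estimate on almost the whole disc.

\begin{lem}\label{conc}
Let $X$ be carried by $\gamma$ over $D_R$. Assume $|w|\leq N^{-2}(|z|/R)^N$ and $w=O(|z|^{3N/2})$. Then
\[
|w|\leq C(|z|/R)^{5N/4}\qquad\text{for }|z|\leq R(1-2/N).
\]
\end{lem}

\begin{proof}
The form $\lambda=\im(\bar Z\rmd Z+\bar w\cdot\rmd w)$ is admissible and bounded, and $\rmd\lambda$ controls the area element of $X$. Applying \eqref{S} to $\varphi^2\lambda$ gives
\[
\int_X\varphi^2\leq C\int_X|\rmd\varphi|^2
\]
for all $\varphi$ supported over a compact subset of $D_R^*$. This constant does not depend on $X$.

Let $b=\lceil4N/3\rceil$, $F=w(R/z)^b$, and $\varphi=\chi|F|^{20}$. Lemma \ref{energy} applies with $\sigma=40$. Since $\kappa$ is small, we obtain
\[
\int_X\chi^2|F|^{40}\leq C\int_X|\rmd\chi|^2|F|^{40}.
\]
Let $\chi$ rise from $0$ to $1$ between the radii $s$ and $2s$, and fall to $0$ between $R(1-1/N)$ and $R$. The inner zone contributes $o(1)$ as $s\to0$, because $F\to0$. In the outer zone $|F|\leq CN^{-2}$ and $|\rmd\chi|\leq CN$. Hence the integral of $|F|^{40}$ over $|z|\leq R(1-1/N)$ is at most $C$.

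Consider a point of $X$ with $|z|=r\leq R(1-2/N)$ and $|w|=h>0$, and the ball of radius $h/2$ around it in the coordinates $(Z,w)$. Since $h\leq CN^{-2}r^m$, on this ball $|z|$ differs from $r$ by a factor of at most $1+CN^{-2}$. So $|F|\geq h(R/r)^b/C$ there. By Lemma \ref{lower} the area of $X$ in the ball is at least $h^2/C$. Thus $h^{42}\leq C(r/R)^{40b}$, and $40b/42>5N/4$.
\end{proof}

\subsection{Coefficient inequality}

We call $(\gamma,R,N)$ a {\bf stage} if $g=\hat g+O(t^N)$ and if $X$ is carried by $\gamma$ over $D_R$ with
\[
|w|\leq N^{-10}(|z|/R)^N .
\]

\begin{lem}\label{coeff}
Let $(\gamma,R,N)$ be a stage. Write $\hat g-g=\sum c_kt^k$ and $K=\lfloor3N/2\rfloor$. Then
\[
\sum_{k\leq K}|c_k|R^k\leq CN^{-8}.
\]
\end{lem}

\begin{proof}
We first describe $w$ near $0$. Let $g_*=\sum_{k\leq K}c_kt^k$ and $\gamma'=\gamma+(0,g_*)$. Let $\dot u$ be as in \eqref{jets}, and let $W(z)$ be the $w$-component of $\rmd\Phi_{(z,0)}^{-1}\dot u(z)$. This is a power series of order at least $N$. It equals $g_*$ on the real axis, and it solves $\db W=AW$ because it comes from a family of holomorphic curves. Hence
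\[
W=\sum_{l\geq0}(IA)^lg_*(z).
\]
Let $(z',w')$ be the lift that belongs to $\gamma'$. Proposition \ref{formal} and \eqref{jets} give $f=u(z')+\dot u(z')+O(|z|^{K+1})$. The second derivatives of $\Phi$ in $(Z,w)$ are $O(|z|^{-m})$, and $z'-z=O(|z|^{N-m+1})$. Since $2N-m\geq K+1$, inverting $\Phi$ yields
\begin{equation}\label{wW}
w=W(z)+O(|z|^{K+1})\qquad\text{on }X.
\end{equation}

Next we construct an admissible form that detects $c_k$, for $k\leq K$. Let $A^*$ be the transpose of $A$ for the pairing $\re(\xi\cdot w)$. Consider the monomials $z^a\bar z^b$ with integer exponents of which at least one is non-negative. Extend $I$ to them by the same formula, and put $I=0$ if $b=-1$. Series in these monomials are preserved by $I$, by conjugation, and by multiplication with power series. For a real unit vector $e$ put
\[
\xi=\sum_{l\geq0}(-IA^*)^l\big(z^{-k-1}e\big).
\]
The part of $IA$ or $IA^*$ that raises the total degree by $l+1$ multiplies the sum of the moduli of the coefficients by at most $2a_l$. By \eqref{major} the series for $\xi$ converges on $D_R^*$. On the real axis $\xi=z^{-k-1}e$. Moreover,
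\begin{equation}\label{xi}
|\xi|\leq C|z|^{-k-1},\qquad|\db\xi+A^*\xi|\leq CR^{-k}/|z| .
\end{equation}
Indeed, $\db\xi+A^*\xi$ consists of the terms of $A^*\xi$ with $b=-1$, and these have $a\geq0$.

Define $b_l\geq0$ by
\[
1+\sum_{l\geq1}b_lt^l=\Big(1-2\sum_{l\geq0} a_lt^{l+1}\Big)^{-2}.
\]
By \eqref{major} we have $\sum b_lR^l\leq1/2$. The homogeneous part of degree $-1$ of $\xi\cdot W$ equals $e\cdot c_k/z$ up to an error of at most
\begin{equation}\label{err}
|z|^{-1}\sum_{j<k}b_{k-j}|c_j| .
\end{equation}

We now apply \eqref{S} to the admissible form $\chi\im(\xi\cdot w\,\rmd z)$. Near $0$ let $\chi=\chi_0(|z|/s)$, where $\chi_0$ increases from $0$ to $1$ inside $(1,2)$. Let $\chi$ fall to $0$ between $R(1-2/N)$ and $R(1-1/N)$. Put $\varepsilon=N^{-10}$. By \eqref{lin} the differential has four parts.

\emph{The outer cut-off.} It contributes at most $CN\varepsilon R^{-k}$.

\emph{The linear part.} It equals $\chi\re\big((\db\xi+A^*\xi)\cdot w\big)\im(\rmd\bar z\wedge\rmd z)$. By \eqref{xi} it contributes at most $CR^{-k}\int_X|w||z|^{1-2m}\leq C\varepsilon R^{-k}$.

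\emph{The remainder in \eqref{lin}.} It is bounded by $C\chi|z|^{-k-m}|w|(|\rmd w|+|w|)$. Consider an annulus $r(1-1/N)\leq|z|\leq r$ with $r\leq R(1-1/N)$. Over it, Lemma \ref{energy} gives $\int|\rmd w|^2\leq CN^2\varepsilon^2(r/R)^{2N}$. So the annulus contributes at most $CN\varepsilon^2R^{-k}(r/R)^{2N-k}$. As $2N-k\geq N/2$, the sum over consecutive annuli is at most $CN\varepsilon^2R^{-k}$.

\emph{The inner cut-off.} By \eqref{wW} it contributes
\[
\Big(d^+\int_{D_R^+}+\,d^-\int_{D_R^-}\Big)
\im\big(\rmd\chi_0(|z|/s)\wedge\xi\cdot W\,\rmd z\big)+O(s).
\]
The main term is a Laurent series in $s$ with finitely many negative powers. Its constant term comes from the part of degree $-1$ of $\xi\cdot W$. By \eqref{err}, and because $d^\pm\geq0$, the constant term differs from $\pi d\,e\cdot c_k$ by at most $\pi d\sum_{j<k}b_{k-j}|c_j|$.

The four parts add up to zero. So the Laurent series is bounded as $s\to0$, and its constant term has modulus at most $CN\varepsilon R^{-k}$. Since $d\geq1$ and $e$ is arbitrary,
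\[
|c_k|\leq CN\varepsilon R^{-k}+\sum_{j<k}b_{k-j}|c_j| .
\]
Multiply by $R^k$, sum over $k\leq K$, and use $\sum b_lR^l\leq1/2$.
\end{proof}

\subsection{Iteration}

\begin{prop}\label{newton}
The series $\hat g$ converges. If $u$ is the disc of $(t^m,\hat g)$, then near $0$ the set $X$ equals $u(D_r^+)$ or $u(D_r^-)$.
\end{prop}

\begin{proof}
Fix a large $N_0$ and put $N_j=(5/4)^jN_0$. Choose an arc $\gamma_0$ with $g_0=\hat g+O(t^{N_0})$. After a further dilation $(\gamma_0,1,N_0)$ is a stage and $\|g_0\|_1\leq\kappa/2$. The dilation does not affect the constants.

Let $(\gamma,R,N)$ be the $j$-th stage, and let $\gamma'=\gamma+(0,g_*)$ be as in the last proof. By Lemma \ref{coeff} we have $\|g_*\|_R\leq CN^{-6}$. Since $u_{\gamma'}-u_\gamma$ vanishes to order at least $N$,
\[
|f-u_{\gamma'}(z)|\leq CN^{-6}(|z|/R)^N .
\]
The construction \eqref{lift} with $\tau=z$ applies wherever $|z|<R\big(1-\frac1{2N}\big)$, and it gives
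\begin{equation}\label{ratio}
|z'/z-1|\leq CN^{-6}.
\end{equation}
So $\gamma'$ carries $X$ over $D_{R'}$, where $R'=R(1-1/N)$, and $|w'|\leq N^{-2}(|z'|/R')^N$. By Proposition \ref{formal} we also have $w'=O(|z'|^{3N/2})$.

Put $R''=R'(1-N^{-1/2})$. Lemma \ref{conc} shows that over $D_{R''}$
\[
|w'|\leq C\rme^{-\sqrt N}(|z'|/R'')^{5N/4}.
\]
Hence $(\gamma',R'',5N/4)$ is the next stage. The sums $\sum N_j^{-1/2}$ and $\sum N_j^{-6}$ are arbitrarily small for large $N_0$. So all radii stay above $1/2$, all norms $\|g_j\|_{R_j}$ stay below $\kappa$, and the iteration never stops.

The $g_j$ converge in the norm $\|\cdot\|_{1/2}$, and their limit is $\hat g$. By \eqref{ratio} all lifts $(z_j,w_j)$ are defined on $\{|z_0|<1/4\}$. There $w_j\to0$, and $z_j/z_0$ converges uniformly to a function close to $1$. The limit $z$ of the $z_j$ satisfies $f=u\circ z$, and $\im z\to0$ whenever $f$ tends to a point of $\R^n\setminus0$. Since $u$ is an immersion off $0$, the function $z$ is holomorphic. For small $r$ it is a proper map to $D_r^+\cup D_r^-$. Its image is therefore a union of half-discs, and by indecomposability it is a single one.
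\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{main}]
For the structure statement we may assume that $X$ is indecomposable and not detached. By Proposition \ref{newton} it is one half of a disc $u$ that maps the real axis into $L$. It remains to see that the other half misses $L$ near $0$.

The function $\rho^{-m}\im u_1(\rho\rme^{\rmi\theta})=\sin m\theta+O(\rho)$ is analytic in $(\rho,\theta)$, for $\rho$ of either sign. So near $0$ the set $u^{-1}(L)$ is contained in the union of the real axis and $m-1$ regular analytic curves that cross it at $0$. None of these curves is mapped into $L$, because $X$ misses $L$. By analyticity each of them meets $u^{-1}(L)$ only in $0$, after shrinking the disc.

We turn to the reflection statement. For $o\in L$ let $\hat X_o$ be the union of the full discs in the structure statement. Let $o'\in L$ be close to $o$. Every branch of $\hat X_o$ at $o'$ contains points of $X$ that accumulate at $o'$. By Section \ref{interior} the germ of $\hat X_o$ at $o'$ is therefore the smallest germ of a holomorphic curve that contains the germ of $X$.

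So these germs form a section over $L$ of the sheaf of closed sets that are locally finite unions of discs. A section of a sheaf over a closed subset of a manifold extends to a neighbourhood. We obtain a holomorphic curve $\hat X$ in a neighbourhood $V$ of $L$, and $X\cap V\subset\hat X$ after shrinking $V$. Let $X^-$ consist of the components of the normalisation of $\hat X\setminus L$ that are not mapped into $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{currents}]
The current has no mass on $L$, because $TL$ contains no complex line. By Theorem \ref{int} its support in $M\setminus L$ has a normalisation $S$, and the multiplicity is constant on each component of $S$.

Apply Theorem \ref{main} at $o\in L$. The discs with $u^{-1}(L)=\{0\}$ can be taken injective. A disc with $u^{-1}(L)=(-r,r)$ is a cyclic cover of an injective disc, and the deck transformations preserve the real axis. So a non-trivial one exchanges the two halves, and $u$ is injective on $D_r^+$ for small $r$. After shrinking and deleting repetitions, the punctured discs and the half-discs are disjoint open subsets of $S$.

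We add their centres and diameters to $S$. Two added points are identified if they determine the same indecomposable piece at the same point of $L$. The transition maps extend by the classical Schwarz principle. The result is a Riemann surface with boundary together with a holomorphic map into $(M,L)$. It is compact, because finitely many neighbourhoods cover the intersection of the support with $L$. Finally, we repeat each component according to its multiplicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Restrict each bordered curve to the preimage of $M\setminus L$. This gives a holomorphic curve in $M\setminus L$ with the same current, and its image is dense in the original one. Lemma \ref{conv} is local and so applies in $M$. It yields convergence of the currents and of the supports along a subsequence. The limit is a bordered curve by Theorem \ref{currents}.
\end{proof}

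\section{Generalizations and an example}\label{sec:gen}

\subsection{Varying structures}

In Theorem \ref{compact} the curves may be holomorphic for smooth structures $J^\nu$ that converge to $J$ in $C^\infty_{\mathrm{loc}}$, since Lemma \ref{conv} allows this. Only the limit has to be real analytic.

\subsection{Submanifolds of smaller dimension}

Theorem \ref{main} also holds for a real analytic $L$ with $TL\cap JTL=0$ and $\dim L<n$. Locally $L$ lies in a real analytic totally real $L'$ of dimension $n$, and we apply the structure statement to $X\setminus L'$. Suppose that the diameter of a half-disc is not mapped into $L$. After shrinking, it meets $L$ only at the centre. By unique continuation across the diameter, $X$ then contains the whole punctured disc. So the structure statement holds for $L$, and the reflection statement follows as before.

\subsection{Smooth boundary conditions}\label{smooth}

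Let $E_j=[s_j,t_j]$ be disjoint intervals in $(0,1)$ that converge to $0$, and let $E$ be the closure of their union. The function
\[
F_j(z)=\rmi\Big(\sqrt{(z-s_j)(z-t_j)}-z+\frac{s_j+t_j}2\Big),
\]
with the root asymptotic to $z$, is bounded and holomorphic on $\C P^1\setminus E_j$. Its imaginary part extends continuously to $E_j$ and is affine there. So there is a smooth function $H_j$ on $\R P^1$ that equals $\im F_j$ on $E$. For sufficiently small $\varepsilon_j>0$ the series $F=\sum\varepsilon_jF_j$ converges uniformly, and $H=\sum\varepsilon_jH_j$ is smooth. The surface
\[
L=\big\{(z,w)\in\R P^1\times\C : \im w=H(z)\big\}
\]
is totally real in $\C P^1\times\C$.

The graph of $F$ over $\C P^1\setminus E$ has compact closure, and its cluster set lies in $L$. By Lemma \ref{stokes} it defines a holomorphic current with boundary in $L$. The boundary contains a circle over each $E_j$. This circle is a connected component of the intersection of $L$ with the closure of the graph, because $\im F-H$ behaves like a square root just outside $E_j$. A bordered curve has only finitely many boundary circles. Hence Theorem \ref{currents} fails for this smooth $L$, and so does the structure statement of Theorem \ref{main}, although the complex structure is integrable.

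\end{document}
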